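\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Dec}{\mathrm{Dec}}

\begin{document}
\sloppy

\begin{center}
{\Large\bf Classical Hardness of Quantum Computation That Is Never Entangled}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
A quantum computation on pure states must create entanglement in order to achieve a superpolynomial speed-up. Jozsa and Linden asked in 2002 whether the same is true of mixed states, and Aaronson included this question in his ten semi-grand challenges of 2005. This paper gives a negative answer for sampling, under a Diffie--Hellman assumption. We construct circuits of one- and two-qubit gates whose state is exactly and fully separable after every gate, and whose output passes an efficient classical test with overwhelming probability. A classical polynomial-time algorithm that passes this test with inverse-polynomial probability would solve the decisional Diffie--Hellman problem in time $2^{O(\sqrt{\lambda})}$, in groups of order about $2^{\lambda}$ for which the best known attacks take about $2^{\lambda/2}$ steps. Under the assumption, therefore, separable circuits cannot be simulated efficiently even within total variation distance $0.99$. For computations with one output bit we prove two oracle separations. One of them is unconditional and exponential, and its quantum algorithm has neither entanglement nor discord after any step.

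\smallskip
\noindent{\sf Key words:} quantum computing, mixed state, separable state, classical simulation, sampling, lossy encryption, decisional Diffie--Hellman problem, oracle separation
\end{abstract}

\section{Background, the Problem, and an Overview of the Results}\label{sec:intro}

Since the discovery of Shor's algorithms \cite{Sho97}, entanglement has been the most common explanation for the power of quantum computers. For pure states this explanation rests on theorems. Jozsa and Linden \cite{JL03} and Vidal \cite{Vid03} proved that a pure-state computation with suitably bounded entanglement has an efficient classical simulation.

For mixed states, the absence of entanglement is expressed by \emph{separability}: the state is a probabilistic mixture of products of one-qubit states. Such a state may need exponentially many parameters, and a gate may entangle every member of a given mixture while the mixture itself stays separable. Jozsa and Linden \cite{JL03} therefore asked whether a computation that is separable after every step can be simulated classically in polynomial time, and they suggested that it cannot. Aaronson \cite{Aar05} later listed the question as one of his \emph{semi-grand challenges}.

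Progress has been limited to special cases. Braunstein et al.~\cite{BCJ99} showed that a sufficiently diluted state is always separable. Diluting an entire computation in this way, however, leaves an exponentially small signal \cite{LP01}. Biham, Brassard, Kenigsberg, and Mor \cite{BBKM04} extracted a tiny advantage from such a signal, and Kenigsberg, Mor, and Ratsaby \cite{KMR06} obtained a linear gap in exact query complexity without entanglement. Van den Nest \cite{VdN13} showed that a small but nonzero amount of entanglement suffices for universal computation. In the opposite direction, Eastin \cite{Eas10} and Cable and Browne \cite{CB15} simulated circuits of small unitary gates whose states are \emph{concordant}, that is, diagonal in a product basis. Yoganathan and Cade \cite{YC19} gave a simulation argument for separable circuits in the one-clean-qubit model \cite{KL98}. In November 2026, Mansell \cite{Man26} exhibited a gap in that argument and left the challenge open. To our knowledge, no superpolynomial advantage has been established for separable computation with bounded error.

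This paper establishes such an advantage. We obtain three results.

1) The main theorem (Theorem \ref{thm:main}) provides a classical test that separable circuits pass and that efficient classical algorithms fail, provided that the decisional Diffie--Hellman problem (DDH) cannot be solved in time $2^{O(\sqrt\lambda)}$ in standard groups of order about $2^\lambda$. No oracle is involved. Under this hypothesis, separable circuits of size $N$ cannot be sampled in polynomial time even within total variation distance $1-1/\mathrm{poly}(N)$ (Corollary \ref{cor:sampling}). If DDH is exponentially hard, then time $N^{o(\log N)}$ does not suffice either.

2) Under the same hypothesis, a separable computation with a single output bit is hard to simulate if it may call a polynomial-size classical subroutine, as a black box, once and on a classical input (Corollary \ref{cor:onebit}).

3) Unconditionally, there is a decision problem that a concordant computation solves exactly with three quantum queries and that requires exponentially many classical queries (Theorem \ref{thm:oracle}).

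The scope of these results should be stated at once. Jozsa and Linden define the output of a computation to be one measured qubit. Our oracle-free theorem concerns an output of many measured qubits, and we treat the one-qubit case only relative to oracles. The oracle-free gap is superpolynomial but not exponential. Our circuits also reset qubits. This is permitted in the mixed-state model of \cite{JL03}, whose steps are arbitrary two-qubit channels, and our proof depends on it.

Let us briefly explain the idea. Our circuits run a Fourier sampling procedure in the style of Simon and Shor \cite{Sim97,Sho97} on qubits masked by random phase flips. They encrypt each mask bit under its own key and then erase the masks. All but $O(\log N)$ of the keys are \emph{lossy}, so that their ciphertexts carry no information and the corresponding qubits are maximally mixed. The remaining qubits are so few that an inverse-polynomial dilution makes them separable. A classical simulator cannot tell which qubits these are. It must therefore reproduce the correlations of many different small sets of qubits simultaneously, and those correlations together reveal a discrete logarithm.

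Several ingredients are due to others. Lossy encryption from DDH comes from \cite{NP01,PVW08,BHY09}. Hiding the positions on which a party will be checked is the idea behind no-signaling arguments \cite{KRR14} and somewhere binding hashing \cite{HW15}. Circuits whose random input is disclosed only afterwards were studied in \cite{ABKM17,JM24}. We evaluate formulas by the method of Ben-Or and Cleve \cite{BC92}, on mixed qubits as in \cite{ASV06}, and we recover the logarithm from heavy Fourier coefficients as in \cite{AGS03}.

Section \ref{sec:notions} fixes our notation. Section \ref{sec:readonly} introduces the class of circuits that will preserve separability. In Section \ref{sec:main}, the main theorem is divided into two lemmas. The first is proven there and the second, our key lemma, in Section \ref{sec:key}. Section \ref{sec:future} discusses the questions that remain.

\section{Basic Notions and Notation}\label{sec:notions}

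We assume familiarity with density operators and quantum circuits.

\subsection{Strings, Fourier Coefficients, and States}

For binary strings $x$ and $y$, we write $x\oplus y$ for their bitwise XOR and $x\cdot y$ for their inner product modulo $2$. The characteristic string of a set $S$ is $1_S$. Elements of $\Z_p$ are represented by $0,\ldots,p-1$. A \emph{formula} is built from variables and the constant $1$ by binary $\wedge$ and $\oplus$; other Boolean bases change the depth only by a constant factor. We use Hoeffding's inequality in the following form: the average of $M$ independent random variables in $[-1,1]$ exceeds its mean by $\delta$ or more with probability at most $\exp(-M\delta^2/2)$, and likewise in the other direction.

For $Y:\Z_p\to\mathbb{C}$, let $\widehat Y(c)=\E_{e\in\Z_p}[Y(e)\omega^{-ce}]$, where $\omega=\exp(2\pi i/p)$. If $|Y|\le1$, then $\sum_c|\widehat Y(c)|^2\le1$.

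\begin{proposition}[\cite{AGS03}; see also \cite{GLS}]\label{prop:ags}
Given $\tau>0$ and query access to $Y:\Z_p\to\mathbb{C}$ with $|Y|\le1$, a randomized algorithm running in time polynomial in $\log p$ and $1/\tau$ outputs a list that, with probability at least $3/4$, contains every $c$ with $|\widehat Y(c)|>\tau$.
\end{proposition}

A state is \emph{separable} if it is a convex combination of tensor products of one-qubit states. Thus separability always means full separability in this paper. One-qubit channels preserve it. The next lemma is a form of the result of \cite{BCJ99}.

\begin{lemma}\label{lem:ball}
For any state $\rho$ of $m$ qubits and any $0\le\varepsilon\le4^{-m}$, the state $(1-\varepsilon)I/2^m+\varepsilon\rho$ is separable.
\end{lemma}

\begin{proof}
The state equals $2^{-m}(I+\varepsilon\sum_{P\ne I}c_PP)$, where $P$ ranges over tensor products of Pauli matrices and $c_P=\mathrm{tr}(\rho P)\in[-1,1]$. Since $\varepsilon\sum_P|c_P|\le1$, it is a convex combination of $I/2^m$ and the states $(I\pm P)/2^m$. Each of these is a mixture of product eigenvectors.
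\end{proof}

\subsection{Separable Circuits and Their Simulation}

A \emph{circuit} starts with all qubits in $\ket0$ and applies a sequence of gates from the following list: the Hadamard gate $H$, the gate $T=\mathrm{diag}(1,\exp(i\pi/4))$, $CNOT$, the one-qubit measurement $MEAS$ in the computational basis (its outcome stays in the qubit), and $RESET$, which replaces one qubit by $\ket0$. Its \emph{output} is the string of outcomes on designated qubits at the end, and its \emph{size} is the number of gates. Note that $Z=T^4$ and $NOT=HT^4H$.

\begin{definition}
A circuit is \emph{separable} if the state of all its qubits is separable after every gate. A \emph{simulator with error $\delta(N)$} is a classical randomized algorithm that, given any separable circuit of size $N$, outputs a string whose distribution is within total variation distance $\delta(N)$ of the circuit's output.
\end{definition}

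Nothing is required of a simulator on other circuits, and we stop it by a clock when its time bound is reached. Classical algorithms are allowed to draw exactly uniform elements of $\Z_p$, which rejection sampling achieves with negligible failure probability. Our quantum circuits will use fair coins only.

\subsection{Shallow Groups and Lossy Encryption}

A \emph{group family} is a set of descriptions of cyclic groups $G=\langle g\rangle$ of odd prime order $p$. We always write $\lambda=\lceil\log_2p\rceil$. The description, which includes $g$ and $p$, has length $\mathrm{poly}(\lambda)$. Elements are identified with unique codes of length $\ell=\mathrm{poly}(\lambda)$, which can be recognized and multiplied in polynomial time. The family is \emph{shallow} if, given $G$ and any $P_1,\ldots,P_{4\lambda}\in G$, we can construct in time $2^{O(\sqrt\lambda)}$ formulas of depth $O(\sqrt\lambda)$ for the bits of $\prod_iP_i^{x_i}$ as functions of $x\in\{0,1\}^{4\lambda}$.

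The standard example consists of the subgroups of order $p$ of $\Z_{p'}^*$, where $p'$ is a prime of at most $\lambda^4$ bits. This family is shallow because iterated multiplication and division have polynomial-time constructible circuits of logarithmic depth \cite{BCH86}.

A \emph{key} is a triple $K=(g^a,g^b,g^c)$. It is \emph{binding} if $c=ab$ in $\Z_p$, and \emph{lossy} otherwise. \emph{DDH} is the problem of deciding whether a given key is binding.

\begin{hypothesis}\label{hyp}
There is a shallow group family for which no bounded-error randomized classical algorithm decides DDH in time $2^{O(\sqrt\lambda)}$.
\end{hypothesis}

This is a worst-case hypothesis about uniform algorithms. In the above example with large $p'$, the best algorithms known to us are the generic ones, which take about $2^{\lambda/2}$ steps.

To encrypt a bit $t$ under $K$, draw $r,r'\in\{0,\ldots,2^\lambda-1\}$ uniformly. If $r\ge p$ or $r'\ge p$, let $\Enc_K(t)=\bot$. Otherwise, let
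\[
\Enc_K(t)=\bigl(g^r(g^b)^{r'},\;(g^a)^r(g^c)^{r'}g^t\bigr).
\]
The probability of avoiding $\bot$ is $\eta=(p/2^\lambda)^2>1/4$. For a binding key, let $\Dec_K(k)=(-1)^t$ if $k=(A,A^ag^t)$ with $A\in G$ and $t\in\{0,1\}$, and let $\Dec_K(k)=0$ for every other string $k$. Anyone who knows $a$ can compute $\Dec_K$. The following facts are standard \cite{NP01,NR04}.

\begin{lemma}\label{lem:lossy}
\begin{enumerate}
\item If $K$ is binding, then $\Dec_K(\Enc_K(t))=(-1)^t$ unless $\Enc_K(t)=\bot$.
\item If $K$ is lossy, then the distribution of $\Enc_K(t)$ does not depend on $t$.
\item Given any key, we can efficiently produce independent keys that are uniformly distributed among the binding keys if the given key is binding, and among the lossy keys otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) is immediate. For (2), the map $(r,r')\mapsto(r+br',ar+cr')$ has determinant $c-ab\ne0$, so a ciphertext other than $\bot$ is uniform on $G^2$. For (3), draw $\alpha,\beta\in\Z_p$ and $\zeta\in\Z_p^*$ uniformly, and set $a'=\zeta a+\alpha$, $b'=b+\beta$, and $c'=\zeta c+\alpha b+\zeta\beta a+\alpha\beta$. The key $(g^{a'},g^{b'},g^{c'})$ is computable from $K$. The pair $(a',b')$ is uniform and independent of $\zeta$, and $c'-a'b'=\zeta(c-ab)$.
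\end{proof}

\section{A Class of Circuits That Preserves Separability}\label{sec:readonly}

The quantum part of our computation must evaluate a complicated function without any clean workspace. We isolate the circuits that will do so and the invariant that they maintain.

\subsection{Definition of Read-Only Circuits}

Consider $n$ \emph{index qubits} and three \emph{work qubits} $R_1,R_2,R_3$.

\begin{definition}\label{def:readonly}
The \emph{read-only circuits} are the gate sequences obtained by the following rules.
\begin{enumerate}
\item[I.] The initial gates: 1) $H$ on a work qubit; 2) $T$ on any qubit; 3) a $CNOT$ whose target is a work qubit.
\item[II.] The composition rule: the concatenation of two read-only circuits is read-only.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:toffoli}
The Toffoli gate with controls $a,b$ and target $c$ is a constant-length sequence of $H$, $T$, and $CNOT$ gates with the following properties. It is read-only whenever $b$ and $c$ are work qubits, and it takes every basis state through product states only.
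\end{lemma}

\begin{proof}
The Toffoli gate is the diagonal gate $(-1)^{abc}$ conjugated by $H$ on $c$. For bits $a,b,c$, we have
\[
4abc=a+b+c-(a\oplus b)-(a\oplus c)-(b\oplus c)+(a\oplus b\oplus c).
\]
For each of the seven terms, compute the parity onto its last variable by $CNOT$s, apply $T$ or $T^7$ according to the sign, and undo the $CNOT$s. The qubit $a$ is never a target and never receives $H$, which gives the first property. The qubit $c$ is never a control, so $a$ and $b$ remain in basis states on a basis input. This gives the second property.
\end{proof}

It follows that every classical randomized computation with fair coins can be carried out by a separable circuit, with polynomial overhead. A coin is $H$ followed by $MEAS$. The state is diagonal between logical operations, and it is a mixture of product states during them.

\subsection{Basic Properties}

The first property adapts the construction of \cite{BC92}.

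\begin{lemma}\label{lem:phase}
From a formula $\varphi(x_1,\ldots,x_n)$ of depth $D$, we can construct in polynomial time a read-only circuit of size $O(4^D)$ that maps $\ket{x}\ket{R}$ to $(-1)^{\varphi(x)}\ket{x}\ket{R}$ for all $x\in\{0,1\}^n$ and $R\in\{0,1\}^3$.
\end{lemma}

\begin{proof}
For distinct $i,j\in\{1,2,3\}$, we inductively build a circuit $A_{ij}[\varphi]$ that adds $\varphi(x)R_j$ to $R_i$ modulo $2$ and changes nothing else. For $\varphi=1$ it is a $CNOT$, and for a variable it is a Toffoli gate. For $\varphi\oplus\psi$, concatenate $A_{ij}[\varphi]$ and $A_{ij}[\psi]$. For $\varphi\wedge\psi$, let $k$ be the third index and apply $A_{ik}[\varphi]$, $A_{kj}[\psi]$, $A_{ik}[\varphi]$, $A_{kj}[\psi]$ in this order. This restores $R_k$ and adds $\varphi R_k+\varphi(R_k+\psi R_j)=\varphi\psi R_j$ to $R_i$.

Applying ``$A_{12}[\varphi]$, then $Z$ on $R_1$'' twice multiplies a basis state by $(-1)^{\varphi(x)R_2}$. Do this, flip $R_2$, do it again, and flip $R_2$ back. The total phase is $(-1)^{\varphi(x)}$.
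\end{proof}

Let $S$ be a set of index qubits, and let $\varepsilon=4^{-(|S|+3)}$. We call a state of the index and work qubits \emph{$S$-diluted} if it is a convex combination of states
\begin{equation}\label{eq:diluted}
\ket{x}\bra{x}\otimes\bigl((1-\varepsilon)I/2^{|S|+3}+\varepsilon\rho\bigr),
\end{equation}
where $\ket x$ is a basis state of the index qubits outside $S$, and $\rho$ is any state of $S$ together with the work qubits.

\begin{lemma}\label{lem:diluted}
Every $S$-diluted state is separable. If a read-only circuit is applied to an $S$-diluted state, then the state is $S$-diluted after every gate.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:ball}. For the second, each initial gate of Definition \ref{def:readonly} maps $\ket x\ket\phi$ to $\ket x\,U_x\ket\phi$ for some unitary $U_x$ on $S$ and the work qubits. It therefore replaces $\rho$ in (\ref{eq:diluted}) by $U_x\rho U_x^\dagger$.
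\end{proof}

Notice that a read-only circuit does not depend on $S$. This allows us to keep $S$ secret.

\section{Main Contributions}\label{sec:main}

\subsection{A Test That Separable Circuits Pass}\label{sec:test}

Fix a shallow family and a group $G$ in it with $\lambda\ge64$. We set
\[
w=\lceil\sqrt\lambda\,\rceil,\qquad B=2^w,\qquad \varepsilon=4^{-(3w+3)},\qquad \gamma=2^{-15w-8},\qquad M=8B/\gamma^2 .
\]
The index qubits are labeled by $J=\{1,2,3\}\times\{0,\ldots,w-1\}\times\{0,\ldots,B-1\}$, so that $n=3wB$. Since $p\le B^w$, each entry of a triple $e=(e_1,e_2,e_3)\in\Z_p^3$ has a base-$B$ expansion $e_u=\sum_{j<w}e_{u,j}B^j$. We encode $e$ by the set
\[
S(e)=\{(u,j,e_{u,j}) : 1\le u\le3,\ 0\le j<w\}\subseteq J,
\]
which has exactly $3w$ elements. Given $q\in G$, for $i=(u,j,v)\in J$ let $P_i=g^{vB^j}$ if $u\in\{1,3\}$ and $P_i=q^{vB^j}$ if $u=2$. For $x\in\{0,1\}^J$, let $F(x)=\prod_{i\in J}P_i^{x_i}$.

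In the test, a classical \emph{verifier} sends a circuit to a \emph{prover} and checks the reply.

\medskip\noindent{\bf The verifier's choices.}
Draw $d\in\Z_p^*$ uniformly and set $q=g^d$. Then make the following choices independently for each of $M$ \emph{rounds}.
\begin{enumerate}
\item[1)] Draw $h\in\{0,1\}^\ell$ and $\sigma\in\{+1,-1\}$ uniformly.
\item[2)] If $\sigma=+1$, draw $e$ uniformly from the plane $\Pi=\{e\in\Z_p^3: e_1+de_2+e_3=0\}$. If $\sigma=-1$, draw $e$ uniformly from $\Z_p^3$. Let $S=S(e)$.
\item[3)] For each $i\in S$, draw a uniform binding key $K_i$ and remember its exponents. For each $i\in J\setminus S$, draw a uniform lossy key $K_i$.
\end{enumerate}

\noindent{\bf The circuit.}
The circuit $C$ is constructed from $q$, the strings $h$, and the keys alone. It performs each round on fresh qubits, as follows.
\begin{enumerate}
\item[(a)] Classically, draw $t\in\{0,1\}^J$ uniformly and compute $k_i=\Enc_{K_i}(t_i)$ for all $i\in J$, with independent coins. With probability $\varepsilon$ let $z=t$; otherwise let $z$ be a fresh uniform string. Write $z$ on the index qubits and three fresh random bits on the work qubits. Reset all qubits of this round except the index qubits, the work qubits, and those holding $k=(k_i)_{i\in J}$.
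\item[(b)] Apply $H$ to every index qubit.
\item[(c)] Apply the read-only circuit of Lemma \ref{lem:phase} for $\varphi(x)=h\cdot F(x)$.
\item[(d)] Apply $H$ to every index qubit and measure all qubits. Output $k$ and the outcome $m\in\{0,1\}^J$ on the index qubits.
\end{enumerate}

\noindent{\bf The verdict.}
The prover's reply is parsed as $M$ pairs $(k,m)$, with missing bits read as $0$. Whenever $K_i$ is binding, put $y_i=(-1)^{m_i}\Dec_{K_i}(k_i)$. The \emph{score} of a round is $\sigma\prod_{i\in S}y_i$. The verifier \emph{accepts} if the average score is at least $\gamma$.

\begin{theorem}[Main Theorem]\label{thm:main}
The verifier runs in time $2^{O(\sqrt\lambda)}$ and has the following properties.
\begin{enumerate}
\item Every circuit $C$ that it sends is separable. A prover that returns the output of $C$ is accepted with probability at least $1-\exp(-B)$.
\item Suppose that a classical prover always halts within $W$ steps and is accepted with probability at least $\nu$, where $\nu\ge8\exp(-B)$. Then, given the prover, $W$, and $\nu$, a classical algorithm decides DDH in $G$ with bounded error on every input in time $(W+2^{O(\sqrt\lambda)})\cdot O(1/\nu)$.
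\end{enumerate}
\end{theorem}

Since $C$ has at least $B\ge2^{\sqrt\lambda}$ gates, the verifier's running time is polynomial in the size of $C$. We divide the theorem into two lemmas.

\begin{lemma}\label{lem:complete}
The verifier runs in time $2^{O(w)}$, and Statement 1 of Theorem \ref{thm:main} holds.
\end{lemma}

\begin{proof}
[size] We can write $F(x)=g^{a(x)}q^{b(x)}$, where $a(x)$ and $b(x)$ are sums, selected by $x$, of at most $n$ fixed integers $vB^j\bmod p$. These sums are below $np\le2^{2\lambda}$. By carry-save addition, their bits have formulas of depth $O(\log n+\log\lambda)=O(w)$. Apply shallowness to the $4\lambda$ elements $g^{2^s}$ and $q^{2^s}$ with $0\le s<2\lambda$, and substitute those formulas. This gives a formula of depth $O(w)$ for $h\cdot F(x)$, so Step (c) has size $2^{O(w)}$. The remaining steps, the number $M$, and the verdict are clearly bounded by $2^{O(w)}$ as well.

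[separability] The state of $C$ is a tensor product over the rounds, so it suffices to consider one round. Step (a) is classical and thus separable, by the remark after Lemma \ref{lem:toffoli}. Afterwards the register $k$ is classical and is not changed again, so we may condition on its value.

Given $k$, the bits $t_i$ are independent. By Lemma \ref{lem:lossy}(2), those with $i\notin S$ are exactly uniform. The choice between $z=t$ and a fresh string is independent of $(t,k)$, and every record of that choice and of $t$ has been reset. Hence the conditional state of the index and work qubits is
\[
(I/2)^{\otimes(n-3w)}\otimes\bigl((1-\varepsilon)I/2^{3w+3}+\varepsilon\rho_k\bigr)
\]
for some state $\rho_k$ of $S$ and the work qubits. Each gate of Step (b) preserves this form, and a state of this form is $S$-diluted. By Lemma \ref{lem:diluted}, the state is separable throughout Steps (b) and (c). Step (d) consists of one-qubit gates.

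[acceptance] Fix $d$, so that the rounds are independent. Consider one round, and let
\[
A(e)=\Pr_x[F(x\oplus1_S)=F(x)]\qquad(S=S(e)).
\]
Given $z$ and $h$, the index qubits after Step (c) are in the state $2^{-n/2}\sum_x(-1)^{z\cdot x+h\cdot F(x)}\ket x$. The expectation of $(-1)^{1_S\cdot m}$ is the expectation of $\prod_{i\in S}X_i$ in this state, where $X_i$ is the Pauli matrix $X$ on qubit $i$. It equals
\[
(-1)^{1_S\cdot z}\;\E_x\bigl[(-1)^{h\cdot(F(x)\oplus F(x\oplus1_S))}\bigr].
\]
Its average over $h$ is $(-1)^{1_S\cdot z}A(e)$. Moreover, $\E[(-1)^{1_S\cdot(z\oplus t)}]=\varepsilon$. With probability $\eta^{3w}$, independently of $(t,z,h,m)$, no $k_i$ with $i\in S$ is $\bot$. By Lemma \ref{lem:lossy}(1), it follows that $\E[\prod_{i\in S}y_i\mid\sigma,e]=\varepsilon\eta^{3w}A(e)$.

Next we estimate $A(e)$. Flipping $x_i$ multiplies $F(x)$ by $P_i^{1-2x_i}$. Therefore, with $(\delta_1,\delta_2,\delta_3)=(1,d,1)$ and independent uniform signs $s_{u,j}$,
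\[
A(e)=\Pr_s\Bigl[\,\sum_{u,j}s_{u,j}\,\delta_u\,e_{u,j}B^j\equiv0\pmod p\Bigr].
\]
If $e\in\Pi$, the two constant choices of signs satisfy this congruence, and so $A(e)\ge2\cdot2^{-3w}$.

For $e$ uniform on $\Z_p^3$, fix $s$, $e_2$, and $e_3$. The map $e_1\mapsto\sum_js_{1,j}e_{1,j}B^j$ takes integer values in $(-B^w,B^w)$. It is injective, as is seen by looking at the lowest digit at which two arguments differ. Since $w^2\le\lambda+2w$ and $p>2^{\lambda-1}$, at most $2B^w/p+1\le2^{2w+3}$ values of $e_1$ satisfy the congruence. Thus $\E_e[A(e)]\le2^{2w+4-\lambda}\le2^{-3w}$, where we used $\lambda\ge64$.

The expected score of a round is consequently at least
\[
\tfrac12\,\varepsilon\,\eta^{3w}\,(2\cdot2^{-3w}-2^{-3w})\ \ge\ 2^{-1}\cdot2^{-6w-6}\cdot2^{-6w}\cdot2^{-3w}\ =\ 2\gamma .
\]
By Hoeffding's inequality, the verifier rejects with probability at most $\exp(-M\gamma^2/2)\le\exp(-B)$.
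\end{proof}

\begin{lemma}[Key Lemma]\label{lem:key}
Statement 2 of Theorem \ref{thm:main} holds.
\end{lemma}

We defer the proof of Lemma \ref{lem:key} to Section \ref{sec:key} and first draw the consequences of the theorem.

\subsection{Hardness of Classical Simulation}

\begin{corollary}\label{cor:sampling}
Let $\kappa>0$ be a constant and let $W$ be a nondecreasing time bound. Suppose that separable circuits have a simulator with error $1-N^{-\kappa}$ and running time $W(N)$. Then DDH in every shallow family can be decided in time $2^{O(\sqrt\lambda)}\cdot W(2^{O(\sqrt\lambda)})$. In particular, $W$ is not polynomial under Hypothesis \ref{hyp}. If some shallow family admits no DDH algorithm of time $2^{o(\lambda)}$, then $W(N)$ is not $N^{o(\log N)}$.
\end{corollary}

\begin{proof}
Let $N_0=2^{O(w)}$ bound the size of $C$, and use the simulator as the prover. For each outcome of the verifier's choices, $C$ is separable, so the simulator's acceptance probability is below that of $C$ by at most $1-N_0^{-\kappa}$. Hence it is accepted with probability at least $N_0^{-\kappa}-\exp(-B)$. Because $B=2^w$, for large $\lambda$ this is at least $\nu=N_0^{-\kappa}/2\ge8\exp(-B)$. Apply Theorem \ref{thm:main}(2). For the last claim, note that $N_0^{o(\log N_0)}=2^{o(\lambda)}$.
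\end{proof}

We turn to computations with one output bit. Let $\mu$ be a uniform bit, independent of the verifier's choices. Let $O$ be the function that maps a reply to $\mu$ if the verifier accepts it, and to $0$ otherwise. It is computed by a classical circuit of size polynomial in the size of $C$. Running $C$ and querying $O$ once on its measured output is a separable computation, and it returns $\mu$ with probability at least $1-\exp(-B)$.

\begin{corollary}\label{cor:onebit}
For the family in Hypothesis \ref{hyp}, no classical polynomial-time algorithm that is given $C$ and black-box access to $O$ outputs $\mu$ with probability at least $2/3$ for all sufficiently large groups $G$.
\end{corollary}

\begin{proof}
Suppose that such an algorithm exists and makes at most $Q=2^{O(w)}$ queries. Run it with every query answered by $0$. This run is independent of $\mu$, and it agrees with the true run unless one of its queries is a reply that the verifier accepts. If the latter event has probability $\xi$, then $2/3\le(1-\xi)/2+\xi$, and so $\xi\ge1/3$. A prover that performs this run and returns a random one of its queries is accepted with probability at least $1/(3Q)$. Theorem \ref{thm:main}(2) now contradicts the hypothesis.
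\end{proof}

\subsection{An Unconditional Exponential Separation}

If oracles may be queried in superposition, then erasing a mask gives an exponential separation with no hypothesis. A \emph{query} to a function $f$ is the single gate $\ket{x}\ket{v}\mapsto\ket{x}\ket{v\oplus f(x)}$. The symbols in this subsection are independent of those of Section \ref{sec:test}.

\begin{theorem}\label{thm:oracle}
For every $n$, there is a distribution of pairs $(O,\mu)$, where $O$ is a triple of functions on strings of length $O(n)$ and $\mu$ is a bit, with the following properties.
\begin{enumerate}
\item A uniform circuit with $O(n)$ gates and three queries outputs $\mu$ with certainty. After each gate and each query, its state is diagonal in a product basis that does not depend on $O$.
\item Every classical algorithm making $Q$ queries outputs $\mu$ with probability at most $1/2+Q^22^{-n}$.
\end{enumerate}
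Consequently, relative to some oracle, concordant polynomial-time computation decides a language outside $\mathrm{BPP}$.
\end{theorem}

\begin{proof}
Choose the following objects uniformly and independently: a linearly independent tuple $v_1,\ldots,v_n\in\F_2^{2n}$, a vector $\beta\in\F_2^n$, a function $\theta:\F_2^{2n}\to\F_2^n$, a permutation $\pi$ of $\F_2^n\times\F_2^n$, and a bit $\mu$. Let $V$ be the span of the $v_i$, let $L(t)=(t\cdot v_i)_{i\le n}$, and let $\kappa(k)$ be the first half of $\pi^{-1}(k)$. The oracle $O=(E,f,D)$ is defined as follows.
\begin{itemize}
\item $E(t,r)=\pi(L(t),\,r\oplus\theta(t))$ for $t\in\F_2^{2n}$ and $r\in\F_2^n$.
\item $f:\F_2^{2n}\to\F_2$ is uniform subject to $f(x\oplus v_i)=f(x)\oplus\beta_i$ for all $x$ and $i$.
\item $D(k,m)=\mu$ if $L(m)=\kappa(k)\oplus\beta$, and $D(k,m)=0$ otherwise.
\end{itemize}

(1) Draw $t$ and $r$ by coin tosses, query $k=E(t,r)$, and reset $r$. Given $k$, the string $t$ is uniform on $\{t:L(t)=\kappa(k)\}$, since each such $t$ has exactly one matching $r$. Applying $H$ to every qubit of $t$ yields $\rho_{\kappa(k)}$, where
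\[
\rho_\kappa=2^{-2n}\sum_{a\in\F_2^n}(-1)^{a\cdot\kappa}X^{v(a)},\qquad v(a)=\sum_ia_iv_i,
\]
and $X^v$ denotes the shift $\ket x\mapsto\ket{x\oplus v}$. Query $f$ with the target qubit in $H\ket1$. Conjugation by the phase $(-1)^{f(x)}$ multiplies $X^{v(a)}$ by $(-1)^{a\cdot\beta}$, so the state becomes $\rho_{\kappa(k)\oplus\beta}$. Applying $H$ again and measuring gives $m$ with $L(m)=\kappa(k)\oplus\beta$. Output $D(k,m)$, which is $\mu$. Every $\rho_\kappa$ is diagonal in the Hadamard basis. Each of the other steps is a classical operation on diagonal qubits or a fixed one-qubit change of basis.

(2) We may assume that $Q\le2^n$ and that no query is repeated. Consider three events.
\begin{itemize}
\item $\mathcal B_1$: two queries to $f$ differ by an element of $V$.
\item $\mathcal B_2$: some query to $D$ satisfies $L(m)=\kappa(k)\oplus\beta$.
\item $\mathcal B_3$: two queries to $E$ have the same value of $(L(t),r\oplus\theta(t))$.
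\end{itemize}
In Game 1, answer the queries to $f$ by independent uniform bits and the queries to $D$ by $0$. The values of $f$ on distinct cosets of $V$ are independent and uniform, even given all the other objects. Hence the true run can be coupled with Game 1 so that they agree until $\mathcal B_1\cup\mathcal B_2$ occurs. The run in Game 1 does not involve $\mu$ or $\beta$. It therefore outputs $\mu$ with probability $1/2$, and $\mathcal B_2$ has probability at most $Q2^{-n}$ in it.

In Game 2, we additionally answer each query to $E$ by a uniform string among those not used before. Games 1 and 2 can be coupled to agree until $\mathcal B_3$ occurs, so $\mathcal B_1\cup\mathcal B_3$ has the same probability in both. The run in Game 2 is independent of $V$ and $\theta$. A fixed nonzero vector lies in $V$ with probability below $2^{-n}$. Two distinct queries $(t,r)$ and $(t',r')$ cannot collide if $t=t'$, and otherwise they collide with probability at most $2^{-n}$. Thus $\mathcal B_1\cup\mathcal B_3$ has probability at most $\binom Q22^{-n}$. Adding the bounds gives (2).

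For the last claim, the language is $\{1^n:\mu_n=1\}$, where $(O_n,\mu_n)$ is chosen from the support of the above distribution for each $n$. To defeat a given polynomial-time machine, take a large unused $n$ and fix all other parts of the oracle that the machine can reach on input $1^n$. By (2), some choice of $(O_n,\mu_n)$ makes it err with probability above $1/3$. We treat all machines in turn.
\end{proof}

\section{Proof of the Key Lemma}\label{sec:key}

We return to the notation of Section \ref{sec:test}. Fix a classical prover with time bound $W$ that is accepted with probability $\alpha\ge\nu$.

The \emph{open test} is the test of Section \ref{sec:test} with one change: in Step 3), the keys outside $S$ are also uniform binding keys. The verdict is computed as before. The circuits of the open test need not be separable, but the prover still returns some string within $W$ steps. Let $\alpha'$ be its acceptance probability in the open test. We show that $\alpha'<\nu/2$ lets us recognize lossy keys and that $\alpha'\ge\nu/2$ lets us compute discrete logarithms.

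\subsection{Switching the Keys}\label{sec:switch}

Given a key $K$, consider the following procedure.

\medskip\noindent{\bf Procedure $\mathit{SWITCH}(K)$.}
Act as the verifier, but obtain all keys $K_i$ with $i\notin S$, in all rounds, from $K$ by Lemma \ref{lem:lossy}(3). Run the prover and output the verdict.

\medskip
The verdict requires only the exponents of the keys in $S$, which the procedure has chosen itself. The procedure thus takes time $W+2^{O(w)}$. For every lossy $K$, it reproduces the original test exactly and accepts with probability $\alpha$. For every binding $K$, it reproduces the open test exactly and accepts with probability $\alpha'$.

\subsection{Finding a Round with a Large Mean Score}\label{sec:mean}

In the open test, every position can be decrypted. The reply therefore determines a vector $y\in\{0,\pm1\}^J$ for each round. For such a vector, define
\[
\Phi(y)=\frac12\,\E_{e\in\Pi}\prod_{i\in S(e)}y_i\;-\;\frac12\,\E_{e\in\Z_p^3}\prod_{i\in S(e)}y_i .
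\]

\begin{lemma}\label{lem:mean}
In the open test, with probability at least $\alpha'-\exp(-B)$, some round has $\Phi(y)>\gamma/2$.
\end{lemma}

\begin{proof}
All keys of the open test have the same distribution, whatever the sets $S$ may be. Hence, given $d$, the circuit and the reply are independent of the $M$ pairs $(\sigma,e)$. Condition on $d$, the strings $h$, the keys, and the reply. This fixes the vectors $y$. The scores of the rounds are then independent random variables in $[-1,1]$, and the mean of each is $\Phi(y)$ for the vector $y$ of its round. If all these means are at most $\gamma/2$, Hoeffding's inequality bounds the conditional acceptance probability by $\exp(-M\gamma^2/8)=\exp(-B)$.
\end{proof}

\subsection{Extracting the Logarithm}\label{sec:extract}

\begin{lemma}\label{lem:extract}
There is a randomized algorithm of time $2^{O(w)}$ that, given $q=g^d$ with $d\ne0$ and a vector $y$ with $\Phi(y)>\gamma/2$, finds $d$ with probability at least $1/2$. On any input, it never returns an incorrect logarithm.
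\end{lemma}

\begin{proof}
For $u\in\{1,2,3\}$, define $Y_u:\Z_p\to\{0,\pm1\}$ by $Y_u(e_u)=\prod_{j<w}y_{(u,j,e_{u,j})}$. Each $Y_u$ is easily evaluated from $y$, and $\prod_{i\in S(e)}y_i=Y_1(e_1)Y_2(e_2)Y_3(e_3)$.

The average of $\omega^{c_1e_1+c_2e_2+c_3e_3}$ over $\Pi$ is $1$ if $(c_1,c_2,c_3)=(c,cd,c)$ for some $c$, and it is $0$ otherwise. Its average over $\Z_p^3$ is $1$ for the zero vector and $0$ otherwise. Expanding the $Y_u$ in characters, we obtain
\[
\gamma<2\Phi(y)=\sum_{c\ne0}\widehat Y_1(c)\,\widehat Y_2(cd)\,\widehat Y_3(c).
\]
The map $c\mapsto cd$ is injective. By the Cauchy--Schwarz inequality applied to the second and third factors, the terms with $|\widehat Y_1(c)|\le\gamma/2$ have total absolute value at most $\gamma/2$. The same holds for the terms with $|\widehat Y_2(cd)|\le\gamma/2$, using the first and third factors. Hence there is some $c\ne0$ with
\[
|\widehat Y_1(c)|>\gamma/2\quad\text{and}\quad|\widehat Y_2(cd)|>\gamma/2 .
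\]

Apply Proposition \ref{prop:ags} with $\tau=\gamma/2$ to $Y_1$ and to $Y_2$. With probability at least $1/2$, the first list contains $c$ and the second contains $cd$. For every nonzero $c'$ in the first list and every $c''$ in the second, check whether $g^{c''/c'}=q$, and return $c''/c'$ if so. Since $1/\gamma=2^{O(w)}$, the whole algorithm takes time $2^{O(w)}$.
\end{proof}

These two lemmas yield a procedure for the logarithm of any element $g^a\ne1$.

\medskip\noindent{\bf Procedure $\mathit{LOG}(g^a)$.}
Draw $\zeta\in\Z_p^*$ uniformly and set $q=(g^a)^\zeta$. Draw the strings $h$ and binding keys for all positions, remembering their exponents. Construct the circuit, run the prover, and decrypt all positions. Apply Lemma \ref{lem:extract} to every round. If the logarithm $d$ of $q$ is found, return $a=d/\zeta$.

\medskip
The procedure does not need to know $d=a\zeta$ beforehand, because it never draws the pairs $(\sigma,e)$. As $d$ is uniform on $\Z_p^*$, the prover's input is distributed exactly as in the open test. The procedure takes time $W+2^{O(w)}$, never returns a wrong value, and succeeds with probability at least $(\alpha'-\exp(-B))/2$.

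\subsection{Deciding DDH}

Given $K=(g^a,g^b,g^c)$, we proceed as follows.

1) If $g^a=1$, then $a=0$ is known. Otherwise run $\mathit{LOG}(g^a)$ up to $\lceil16/\nu\rceil$ times. If $a$ has been obtained, answer by checking whether $(g^b)^a=g^c$.

2) Otherwise run $\mathit{SWITCH}(K)$ independently $\lceil200/\nu\rceil$ times. Answer ``lossy'' if at least a $3\nu/4$ fraction of the runs accept, and ``binding'' if not.

An answer given in Step 1) is always correct. There are three cases to check.

(i) Suppose that $K$ is lossy. Each run in Step 2) accepts with probability $\alpha\ge\nu$, so the Chernoff bound shows that the answer is ``lossy'' with probability at least $2/3$.

(ii) Suppose that $K$ is binding and $\alpha'<\nu/2$. By the Chernoff bound again, Step 2) answers ``binding'' with probability at least $2/3$.

(iii) Suppose that $K$ is binding and $\alpha'\ge\nu/2$. Since $\exp(-B)\le\nu/8$, each run of $\mathit{LOG}$ succeeds with probability at least $3\nu/16$. Step 1) therefore answers with probability at least $1-\exp(-3)>2/3$.

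The total time is $(W+2^{O(w)})\cdot O(1/\nu)$. This proves Lemma \ref{lem:key}, and with it Theorem \ref{thm:main}. \qed

\section{Remaining Challenges}\label{sec:future}

\subsection{One Output Bit without an Oracle}

The main open question is whether separable circuits solve a promise problem outside promise-$\mathrm{BPP}$ under a standard assumption. Corollary \ref{cor:onebit} and Theorem \ref{thm:oracle} show that a general simulation, if one exists, cannot treat subroutines as black boxes. To remove the oracle from Corollary \ref{cor:onebit}, it would suffice to publish the verdict in a form that is no more useful to a classical algorithm than black-box access. We do not know how to construct such a form from standard assumptions.

\subsection{Exponential Hardness}

The bound $N^{\Omega(\log N)}$ cannot be improved for the circuits of Section \ref{sec:test}. Exhaustive search finds the binding keys in time $2^{O(\lambda)}=N^{O(\log N)}$. Once $S$ is known, a round can be simulated by sampling $k$ and the basis state in (\ref{eq:diluted}) and then storing a density matrix on $3w+3$ qubits. An exponential separation without oracles would need a way to keep far more than $O(\log N)$ hidden qubits coherent and yet separable.

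\subsection{Circuits without Erasure}

Our circuits are separable because the masks and the coins of the encryption are erased. The argument does not apply to unitary circuits on a mixed product input, and in particular not to the one-clean-qubit case discussed in \cite{YC19,Man26}. It remains possible that separable circuits of that kind can be simulated efficiently.

\end{document}
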